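\documentclass[aps,prl,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\eop}{\hfill$\square$}
\begin{document}

\title{The hard point gas with alternating masses has infinite Green-Kubo conductivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Green-Kubo thermal conductivity of the one-dimensional gas of hard point
particles with alternating masses is infinite, for every mass ratio. The dynamics is
deterministic, the momentum contribution to the current is subtracted, and no ergodic or
hydrodynamic hypothesis is made. With an exponential cutoff at time $t$, the Green-Kubo integral
exceeds $t^{1/5-\epsilon}$ for all large $t$, and exceeds $t^{2-\sqrt3-\epsilon}$ along a
sequence of times. We also prove that the mean width of the sound line, averaged over wave
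numbers up to $K$, is at least an explicit constant times $K^{3/2}$. This last bound has the
Kardar-Parisi-Zhang exponent. The finite conductivity once inferred from simulations of this
model therefore does not survive in the infinite system.
\end{abstract}
\maketitle

According to Fourier's law, a small temperature gradient drives a heat flux
$J=-\kappa\,dT/dx$, with a coefficient that does not depend on the size of the sample. Linear
response theory expresses this coefficient through the equilibrium dynamics,
\begin{equation}
\kappa=\frac1{T^2}\int_0^\infty C(t)\,dt ,
\label{GK}
\end{equation}
where $C(t)$ is the self correlation of the total heat current per unit length. For interacting
Hamiltonian systems with no exact solution, it is an old problem to decide whether this
Green-Kubo integral converges \cite{BLR}.

In one dimension, momentum conservation is expected to make it diverge \cite{LLP}.
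Self-consistent mode coupling, renormalization and nonlinear fluctuating hydrodynamics predict
$C(t)\sim t^{-1+\delta}$ with $\delta=1/3$. They also predict a sound line of width $k^{3/2}$
at wave number $k$, as in the Kardar-Parisi-Zhang (KPZ) class \cite{PR,NR,vB,Spohn,MS}. The
standard test has been the hard point gas with alternating masses, and the simulations
disagree. Garrido, Hurtado and Nadrowski \cite{GHN} measured $C(t)\sim t^{-1.3}$ and concluded
that $\kappa$ is finite. Later fits gave $\delta\simeq0.17$ \cite{Dhar}, $\delta\simeq0.255$
\cite{CP} and $\delta\simeq1/3$ \cite{GNY,CDP}. Normal conduction is seen over a wide range of
sizes when the masses are close \cite{CWCB}. Stationary profiles have also been described by an
exponent that depends on the mass ratio, small for similar masses and near $1/4$ for very
different ones, and conjectured to equal $\delta$ \cite{HG}.

The rigorous results on divergence that we know of use either integrability, as for equal masses
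\cite{Jepsen}, or noise in the dynamics \cite{BBO,BG,LQSY}. The divergence found in \cite{PC}
comes from the overlap of the energy current with the total momentum, which has to be subtracted
in Eq.~(\ref{GK}) \cite{BLR,MS}. The closest work to ours is that of Prosen \cite{Prosen} and
Doyon \cite{Doyon}, who extended Mazur's bound \cite{Mazur} to quadratically extensive charges.
Together with a light cone, this gives a positive lower bound on transport coefficients. Doyon
also derives their divergence, and the KPZ exponent as a bound, but under further assumptions on
dynamical three-point functions which remain unproved.

In this letter we prove the divergence for the model of \cite{GHN}, with no such assumption. As
in \cite{Doyon}, we project the current on an observable that is quadratic in the sound mode.
The new step is to control the lifetime of this observable by the Green-Kubo integral itself. If
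that integral were small, sound would be long lived and would carry so much heat that the
integral would be large. A second argument, based on a contraction inequality for stationary
processes, gives the KPZ exponent for the sound line.

The model consists of point particles on the line that move freely between elastic collisions.
Their masses $m_i$ alternate between two arbitrary positive values. We choose units in which the
density, the temperature and the mean of the two masses are all $1$. The sound speed is then
$c=\sqrt3$, and $\mu_i=1-m_i$ has constant modulus and alternating sign. In equilibrium the
positions $x_i$ form a Poisson process, a fair coin selects one of the two alternating patterns,
and the velocities $v_i$ are independent centered Gaussians of variance $1/m_i$. We write
$\av{\cdot}$ for this average. The infinite dynamics is constructed in (1) below. Define
\begin{equation}
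\xi_i=m_iv_i^2+c\,m_iv_i,\qquad \eta_i=m_iv_i^3-3m_iv_i .
\end{equation}
Here $\eta_i/2$ is the energy current of particle $i$ with the projection on the total momentum
removed. Let $J_L(t)$ be the sum of $\eta_i(t)/2$ over the particles that are in $[0,L]$ at time
$t$, and set
\begin{equation}
C(t)=\lim_{L\to\infty}\frac{\av{J_L(t)J_L(0)}}{L},\qquad
\kappa(t)=\int_0^\infty e^{-s/t}\,C(s)\,ds .
\label{defC}
\end{equation}
We show below that the limit exists. It is the infinite volume counterpart of the correlation
measured at zero total momentum in \cite{GHN}.

\medskip
\noindent{\bf Theorem 1.} {\it For any two masses and any $\epsilon>0$, we have
$\kappa(t)\ge t^{1/5-\epsilon}$ for all sufficiently large $t$. Moreover,}
\begin{equation}
\limsup_{t\to\infty}\frac{\ln\kappa(t)}{\ln t}\ \ge\ 2-\sqrt3=0.2679\ldots
\label{main1}
\end{equation}
{\it In particular, $C(t)$ is not $O(t^{-\beta})$ for any $\beta>\sqrt3-1=0.7320\ldots$}
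\medskip

The right moving sound mode is the field $\sum_i\xi_i(t)\,\delta(x-x_i(t))$. Its covariance is
positive definite and equals $6\delta(x)$ at equal times, by Eq.~(\ref{static}) below. It can
therefore be written as $6\int\frac{dk}{2\pi}\int S_k(d\omega)\,e^{i(kx-\omega t)}$, where the
line shape $S_k$ is a probability measure, defined for almost every $k$. The mean width of the
line, which is even in $k$, and its average are
\begin{equation}
\Gamma(k)=\int|\omega-ck|\,S_k(d\omega),\qquad
\bar\Gamma(K)=\frac1K\int_0^K\Gamma(k)\,dk .
\end{equation}

\medskip
\noindent{\bf Theorem 2.} {\it For any two masses,}
\begin{equation}
\liminf_{K\to0}K^{-3/2}\,\bar\Gamma(K)\ \ge\ \frac1{3\sqrt{2\pi e}} .
\label{main2}
\end{equation}
\medskip

We write $\|X\|_p=\av{|X|^p}^{1/p}$ for random variables, $|f|_p$ for the $L^p$ norm of a
function on the line, and $\hat f(k)=\int e^{-ikx}f(x)\,dx$. Test functions are real, and
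$f_\ell(x)=f(x/\ell)$. The positive constants $A$ and $b$ may change from line to line. They may
depend on the masses, on fixed test functions and on parameters such as $\epsilon$ or $p$, but
never on lengths, times or wave numbers. The proofs take five steps.

\medskip
{\it (1) The infinite dynamics and its light cone:}
For a bounded interval $I$, the $I$-dynamics is obtained by keeping the particles initially in
$I$ and placing elastic walls at its ends. It is a billiard in a simplex. Hence it is defined
for almost every initial condition, has finitely many collisions in finite time, none of them
multiple, and preserves Liouville measure \cite{CFS}. It also conserves the energy and the
sequence of masses, so the equilibrium state restricted to $I$ is stationary.

Following a classical idea \cite{Lanford}, we use stationarity to bound the speeds. Let
$0\le\chi\le1$ be a smooth bump, equal to $1$ on a unit interval and supported in an interval of
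length $3$. The local energy $E(s)=\sum_i\chi(x_i)m_iv_i^2/2$ does not jump at collisions,
because the two partners are at the same point. Between collisions
$\dot E=\sum_i\chi'(x_i)m_iv_i^3/2$. Thus
\[
\sup_{|s|\le\tau}e^{E(s)/4}\le e^{E(0)/4}+\frac14\int_{-\tau}^{\tau}|\dot E(s)|\,e^{E(s)/4}ds .
\]
We have $\av{e^{E/2}}\le e^{3(\sqrt2-1)}$ and $\av{\dot E^2}\le A$, uniformly in $I$. For
$\tau\ge1$ the right side therefore has mean at most $A\tau$. So the probability that a speed
$\ge V$ occurs in a given unit interval, at some time $|s|\le\tau$, is at most
$A\tau e^{-bV^2}$.

Now let $I$ and $I'$ both contain $[x-R,x+R]$, with $R\ge1$, and put $V=R/2\tau$. Suppose that,
in both dynamics, all speeds in $[x-R,x+R]$ stay below $V$ for $|s|\le\tau$. Then no particle
enters the shrinking window $|x'-x|<R-V|s|$ as $|s|$ grows. Inside this window the two
evolutions start from the same particles, and they coincide by induction on the collisions.
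Therefore
\begin{equation}
\mathrm{Prob}\big[\text{the two dynamics differ somewhere in }|x'-x|<R/2,\ |s|\le\tau\big]
\le AR\tau\,e^{-bR^2/\tau^2}.
\label{cone}
\end{equation}
By the Borel-Cantelli lemma, the $[-n,n]$-dynamics almost surely becomes independent of $n$ in
every bounded region of space-time. This defines the infinite dynamics, and Eq.~(\ref{cone})
remains true with $I'=\mathbb R$. By Eq.~(\ref{cone}) the limit does not depend on the center of
the intervals, so its law is invariant under space translations. It inherits invariance under
time translations from the $I$-dynamics.

\medskip
{\it (2) The sound mode and its current:}
In the frame that moves with the sound, define
\[
\phi_s(f)=\sum_if(x_i(s)-cs)\,\xi_i(s)-\int f,\qquad
\psi_s(f)=\sum_if(x_i(s)-cs)\,\eta_i(s).
\]
A collision conserves $\xi_i+\xi_{i+1}$, and $(v_i-c)\xi_i=\eta_i$ because $c^2=3$. This gives
the exact conservation law
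\begin{equation}
\phi_t(f)-\phi_0(f)=\int_0^t\psi_s(f')\,ds .
\label{cons}
\end{equation}
In this frame, the current of the sound mode is twice the heat current. There is no viscous
term, since the momentum current of hard points is itself a conserved density.

For a particle of given mass, Gaussian integration gives
\begin{equation}
\begin{gathered}
\av{\xi}=1,\qquad\av{\eta}=0,\qquad\av{(\xi-1)^2}=5-3\mu,\\
\av{\eta(\xi-1)}=3c\mu,\qquad\av{\eta(\xi-1)^2}=12c(1+\mu).
\end{gathered}
\label{one}
\end{equation}
Write $\phi_0(f)=\sum_if(x_i)(\xi_i-1)+[\sum_if(x_i)-\int f]$. We average first over the
velocities, then over the coin, which removes the terms linear in the $\mu_i$, and last over the
positions. Both fields are centered, and at equal times
\begin{equation}
\av{\phi(f)\phi(g)}=6\int fg,\qquad \av{\psi(f)^2}\le A|f|_2^2,\qquad
\av{\psi(h)\phi(f)\phi(g)}=12c\int fgh .
\label{static}
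\end{equation}
We also have, for every finite $p$,
\begin{equation}
\|\phi_s(f)\|_p+\|\psi_s(f)\|_p\le A\,(|f|_2+|f|_\infty).
\label{mom}
\end{equation}
Indeed, given the positions and masses, the Marcinkiewicz-Zygmund inequality bounds the $L^p$
norms of the centered velocity sums by $A[\sum_if(x_i)^2]^{1/2}$. The remaining Poisson sums
$\sum_if(x_i)$ and $\sum_if(x_i)^2$ have $n$th cumulants $\int f^n$ and $\int f^{2n}$. For
smooth $f$ of compact support, both fields are almost surely continuous at any fixed time, and
hence continuous in $L^p$. By Eq.~(\ref{mom}), this continuity and the identities above extend
to Schwartz functions.

Fix a smooth even $w\ge0$, supported in $[-1,1]$, with $\int w=1$. We define the smoothed fields
\[
u(x,s)=\phi_s(w(\cdot-x)),\qquad y(x,s)=\psi_s(w(\cdot-x)),\qquad Y_t(x)=\int_0^ty(x,s)\,ds .
\]
We write $u_s(f)=\int f(x)u(x,s)\,dx=\phi_s(w*f)$, and likewise $y_s(f)$. These also obey
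Eqs.~(\ref{cons}) and (\ref{mom}).

\medskip
\noindent{\bf Lemma 1.} {\it Let $\tau\ge1$. Let each of $Z$, $Z'$ be a product of one or two
factors $u(x,s)$ or $y(x,s)$ with $|s|\le\tau$. If all positions in $Z'$ are at least $d$ to the
right of all positions in $Z$, then $|\Cov(Z,Z')|\le A\tau e^{-bd/\tau}$.}

\smallskip
{\it Proof.} For $d\le20\tau$ this follows from Eq.~(\ref{mom}). For $d>20\tau$, a factor at
$(x,s)$ involves only particles within $c\tau+1<d/6$ of $x$. Replace it by its value in the
$[x-d/3,x+d/3]$-dynamics, which has the same law. By Eq.~(\ref{cone}) and H\"older's inequality,
these replacements change the covariance by at most
$A(d\tau)^{1/2}e^{-bd^2/\tau^2}\le A\tau e^{-bd/\tau}$.

The new products depend on the initial data in two half lines separated by a gap of length
$d/3$. The two half lines are coupled only through the parity of the number $n$ of particles in
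the gap, which fixes the relative phase of their mass patterns. Since $\av{(-1)^n}=e^{-2d/3}$,
their joint law has density $1\pm e^{-2d/3}$ with respect to the product of the marginals. The
covariance of the new products is thus at most $Ae^{-2d/3}$. \eop
\medskip

Consider linear combinations of such products and of their integrals over bounded regions. For
two such observables let
\[
(X,Z)_*=\int\Cov(X,Z^x)\,dx,\qquad \|X\|_*^2=(X,X)_* ,
\]
where $Z^x$ is the translate of $Z$ by $x$. The integral converges by Lemma 1, and equals the
limit of $L^{-1}\Cov(\int_0^LX^xdx,\int_0^LZ^xdx)$. The form is therefore positive semidefinite.
Time translations preserve it, and space translations act trivially on it.

By Eq.~(\ref{static}), $\int_0^Ly(x,s)\,dx-2J_L(s)$ stays bounded in $L^2$ as $L\to\infty$,
while $\|J_L\|_2\le A\sqrt L$. Hence the limit in Eq.~(\ref{defC}) exists, and
$4C(s)=(y(0,s),y(0,0))_*$. This function is continuous and positive definite, so
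$C(s)=\int e^{i\omega s}\nu(d\omega)$ with $\nu\ge0$ even. Put $Y_s=Y_s(0)$ and
\[
M(t)=1+\max_{0\le s\le t}\|Y_s\|_* .
\]
For $s\le t$ we have $\|Y_s\|_*^2\le4\int\min(t^2,4/\omega^2)\,\nu(d\omega)$, whereas
$\kappa(t)=\int t\,(1+\omega^2t^2)^{-1}\nu(d\omega)$. It follows that
\begin{equation}
M(t)\le1+\sqrt{20\,t\,\kappa(t)} .
\label{Mk}
\end{equation}

\medskip
{\it (3) The heat current at nonzero wave number:}
The Green-Kubo integral involves the current at $k=0$, but sound is damped by the current at
$k\ne0$. To compare the two, let
\[
N_t(k)^2=\int e^{-ikx}\av{Y_t(x)Y_t(0)}\,dx
=\lim_{L\to\infty}\frac1L\Big\|\int_0^Le^{-ikx}\,Y_t(x)\,dx\Big\|_2^2 .
\]
The function $N_t\ge0$ is even, and $N_t(0)=\|Y_t\|_*$. The triangle inequality and stationarity
give $N_{n\tau}\le nN_\tau$ for positive integers $n$. Together with Eq.~(\ref{static}) they
also give $N_t\le At$.

\medskip
\noindent{\bf Lemma 2.} {\it For every $\epsilon>0$, all $t\ge1$ and all $k$,}
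\[
N_t(k)\le A\,t^\epsilon M(t)\,(1+|k|t).
\]

{\it Proof.} Let $B(\tau)=\sup_kN_\tau(k)/(1+|k|\tau)$, so that $B(\tau)\le A\tau$. Fix an
integer $r\ge2/\epsilon$, and set $n=\lfloor t^{1/r}\rfloor$ and $\Lambda=t^{1/r^2}$. We claim
that, for $1\le\tau\le t$ and all $k$,
\begin{equation}
N_\tau(k)\le AM(t)+A\Lambda|k|\tau B(\tau).
\label{step}
\end{equation}
For $|k|\tau\ge1$ this follows from the definition of $B$.

For $|k|\tau\le1$ we argue as for Bernstein's inequality. Let $F=N_\tau^2$ and $R=\Lambda\tau$.
Let $0\le\theta\le1$ be smooth, even, compactly supported and equal to $1$ on $[-1,1]$. Let $G$
be the Fourier transform of $\theta(x/R)\av{Y_\tau(x)Y_\tau(0)}$. Lemma 1 gives
$|F-G|\le A\tau^4e^{-b\Lambda}\le A$. By the convolution theorem,
\[
G''(k)=\frac{R^2}{2\pi}\int F(k-q/R)\,\hat\theta''(q)\,dq .
\]
For $|k|\tau\le1$ we have $F(k-q/R)\le B(\tau)^2(2+|q|)^2$, and so
$|G''(k)|\le AR^2B(\tau)^2$. As $G$ is even, Taylor's formula gives
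$F(k)\le F(0)+A+Ak^2R^2B(\tau)^2$. Since $F(0)\le M(t)^2$ and $M\ge1$, this proves
Eq.~(\ref{step}).

Multiplying Eq.~(\ref{step}) by $n$ and using $N_{n\tau}\le nN_\tau$, we find
\[
B(n\tau)\le A\,nM(t)+A\Lambda B(\tau).
\]
The coefficient of $B(\tau)$ does not contain $n$. We iterate $r$ times, starting from
$\tau=t/n^r\in[1,2^r]$, where $B\le A$. The result is
$B(t)\le A\Lambda^rnM(t)\le At^{2/r}M(t)$. \eop

\medskip
{\it (4) The divergence of the Green-Kubo integral:}
Fix smooth functions $f$ and $g$ such that $f=1$ on $[-3,3]$, $f$ is supported in $[-4,4]$, $g$
is supported in $[-1,1]$, and $\int g=1$. Fix $0<\epsilon<1$. For $1\le\tau\le t$ we set
\[
\ell=\tau t^\epsilon,\qquad Q_s=\ell^{-1}u_s(f_\ell)\,u_s(g_\ell),\qquad Q=Q_0 .
\]
We call a quantity negligible if it is $O(t^{-p})$ for every $p$, uniformly in $\tau$. Since
$\ell\le t^2$, any power of $\ell$ times $e^{-b\ell/\tau}$ is negligible.

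\medskip
\noindent{\bf Lemma 3.} {\it With these choices,}
\begin{equation}
\|Q\|_*\le A\,\ell^{1/2},\qquad
\|Q_\tau-Q\|_*\le A\,t^{2\epsilon}M(\tau)\,\ell^{-1/2},
\label{Qbounds}
\end{equation}
{\it and $(y(0,s),Q)_*-12c$ is negligible, uniformly in $0\le s\le\tau$.}

\smallskip
{\it Proof.} Let $X$ be $Q$ or $Q_\tau-Q$. For $|x|\ge9\ell$, the positions in $X$ and in $X^x$
are at least $|x|-8\ell\ge\ell$ apart. We use Lemma 1 for these $x$, and the Cauchy-Schwarz
inequality for the others, to get
\begin{equation}
\|X\|_*^2\le18\,\ell\,\|X\|_2^2+\text{negligible}.
\label{blocks}
\end{equation}
Equation (\ref{mom}) gives $\|Q\|_2\le A$, which proves the first bound.

By Eq.~(\ref{cons}), the increment $D_f=u_\tau(f_\ell)-u_0(f_\ell)$ equals
$\int f_\ell'(x)Y_\tau(x)\,dx$. Lemma 2 and $\tau\le\ell$ give
\[
\|D_f\|_2^2=\int\frac{dk}{2\pi}\,k^2|\widehat{f_\ell}(k)|^2N_\tau(k)^2
\le At^{2\epsilon}M(\tau)^2\big(|f_\ell'|_2^2+\tau^2|f_\ell''|_2^2\big)
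\le\frac{At^{2\epsilon}M(\tau)^2}{\ell},
\]
and the same holds for $D_g$. Now $\ell(Q_\tau-Q)=D_f\,u_\tau(g_\ell)+u_0(f_\ell)\,D_g$. By
Eq.~(\ref{mom}) with $p$ large, the event that $|u_\tau(g_\ell)|$ or $|u_0(f_\ell)|$ exceeds
$t^\epsilon\sqrt\ell$ has negligible probability. By H\"older's inequality, its contribution to
$\|Q_\tau-Q\|_2$ is negligible too. Hence $\|Q_\tau-Q\|_2\le At^{2\epsilon}M(\tau)/\ell$, and
Eq.~(\ref{blocks}) proves the second bound.

We turn to the overlap. Since $w*f_\ell=1$ on the support of $w*g_\ell$, Eq.~(\ref{static})
gives
\[
(y(0,0),Q)_*=\frac{12c}{\ell}\int(w*f_\ell)(w*g_\ell)=12c .
\]
By stationarity $(y(0,s),Q)_*=(y(0,0),Q_{-s})_*$. It is therefore enough to show that
$(y(0,0),\dot Q_s)_*$ is negligible for $|s|\le\tau$. Equation (\ref{cons}) gives
\[
\ell\,\dot Q_s=y_s(f_\ell')\,u_s(g_\ell)+u_s(f_\ell)\,y_s(g_\ell').
\]
The sum $u_s(f_\ell')y_s(g_\ell)+u_s(f_\ell)y_s(g_\ell')$ is a derivative with respect to space
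translations, so it does not contribute to $(\cdot,\cdot)_*$. Therefore
\[
\ell\,(y(0,0),\dot Q_s)_*=\int dx\,
\big\langle y(x,0)\,[\,y_s(f_\ell')\,u_s(g_\ell)-u_s(f_\ell')\,y_s(g_\ell)\,]\big\rangle .
\]
This is an integral of averages of three centered fields, at positions $x$, $x'$, $x''$ with
$3\ell\le|x'|\le4\ell$ and $|x''|\le\ell$. The three points have diameter
$\Delta\ge\max(2\ell,|x|-\ell)$. One of the two outer points is at least $\Delta/2$ away from
both others. By Lemma 1 the average is at most $A\tau e^{-b\Delta/\tau}$, and its integral is
negligible. \eop
\medskip

{\it Proof of Theorem 1.} Let $a(s)=(Y_s,Q)_*/s$. By Lemma 3, $a(\tau)\ge1$ when $t$ is large.
The observable $Y_{2s}$ is the sum of $Y_s$ and its translate by time $s$, so
\[
a(2s)-a(s)=\frac{(Y_s,\,Q_{-s}-Q)_*}{2s}.
\]
For $s=2^j\tau\le t$, the triangle inequality gives
$\|Q_{-s}-Q\|_*\le(s/\tau)\|Q_\tau-Q\|_*$. Thus
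\[
|a(2s)-a(s)|\le\frac{M(t)\,\|Q_\tau-Q\|_*}{2\tau}.
\]
After at most $\log_2t$ doublings we reach a time $s\in(t/2,t]$, at which
$|a(s)|\le2M(t)\|Q\|_*/t$. We add these estimates and insert Eq.~(\ref{Qbounds}). For all large
$t$ and all $1\le\tau\le t$, the result is the closed inequality
\begin{equation}
1\le A\,t^{3\epsilon}M(t)\left[\frac{M(\tau)}{\tau^{3/2}}+\frac{\tau^{1/2}}{t}\right].
\label{master}
\end{equation}

First take $\tau=t^{4/5}$ and use $M(\tau)\le M(t)$. Then $z=t^{-3/5}M(t)$ satisfies
$z^2+z\ge t^{-3\epsilon}/A$, so $M(t)\ge bt^{3/5-3\epsilon}$. For small $\epsilon$,
Eq.~(\ref{Mk}) now gives $\kappa(t)\ge bt^{1/5-6\epsilon}$ at all large $t$. As $\epsilon$ is
arbitrary, the first assertion follows.

Next suppose that $\kappa(t)=O(t^\delta)$ for some $0<\delta<1$. Then
$M(t)\le At^{(1+\delta)/2}$ for $t\ge1$. Take $\tau=t^{2/(3-\delta)}$. Both terms in the bracket
of Eq.~(\ref{master}) are at most $At^{1/(3-\delta)-1}$. Letting $t\to\infty$ and then
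$\epsilon\to0$, we obtain
\[
\frac{\delta-1}{2}+\frac1{3-\delta}\ge0 .
\]
This means $\delta^2-4\delta+1\le0$, so $\delta\ge2-\sqrt3$, which proves Eq.~(\ref{main1}). The
last assertion follows because $C(t)=O(t^{-\beta})$ with $0<\beta<1$ implies
$\kappa(t)=O(t^{1-\beta})$. \eop

\medskip
{\it (5) The width of the sound line:}
This part does not use Lemmas 2 and 3. For a real stationary process $X_s$, continuous in $L^2$
and with spectral measure $\nu_X$, define
\begin{equation}
[X]^2=\int|\omega|\,\nu_X(d\omega)=\frac1\pi\int_0^\infty\av{(X_s-X_0)^2}\,\frac{ds}{s^2}.
\label{half}
\end{equation}
The second expression shows that $[\cos X]\le[X]$. If $Z$ and $H$ are jointly stationary and $Z$
is differentiable in $L^2$, the spectral theorem and the Cauchy-Schwarz inequality give
$|\av{\dot Z_0H_0}|\le[Z][H]$. Combining these two standard facts,
\begin{equation}
|\av{\dot Z_0\cos X_0}|\le[Z]\,[X].
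\label{key}
\end{equation}
We shall choose $X$ and $Z$ so that the right side is a line width and the left side is a static
average.

\smallskip
{\it Proof of Theorem 2.} Let $f$ and $g$ now be Schwartz functions whose Fourier transforms are
supported in $[-1,1]$ and bounded in modulus by $\sqrt\pi$. Put $\ell=1/K$ and
\[
X_s=(6\ell)^{-1/2}\phi_s(f_\ell),\qquad Z_s=(6\ell)^{-1/2}\phi_s(g_\ell).
\]
By the definition of $S_k$,
\[
[X]^2=\frac{\ell}{2\pi}\int|\hat f(\ell k)|^2\,\Gamma(k)\,dk\le\bar\Gamma(K),
\]
and likewise $[Z]^2\le\bar\Gamma(K)$. We compute $\dot Z_0$ from Eq.~(\ref{cons}). Then
Eq.~(\ref{key}) becomes
\begin{equation}
\Big|\Big\langle\sum_jg'(x_j/\ell)\,\eta_j\,\cos X_0\Big\rangle\Big|
\le\sqrt6\,K^{-3/2}\,\bar\Gamma(K).
\label{key2}
\end{equation}

To find the limit of the left side, let $\alpha_j=(6\ell)^{-1/2}f(x_j/\ell)$, which is uniformly
small. Let $\av{\cdot}_v$ be the average over velocities at given positions and masses, and put
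$\Phi=\av{e^{iX_0}}_v$. By independence,
\[
\Big\langle\sum_jg'(x_j/\ell)\,\eta_j\,e^{iX_0}\Big\rangle_v=\Phi\,W,\qquad
W=\sum_jg'(x_j/\ell)\,
\frac{\av{\eta_je^{i\alpha_j(\xi_j-1)}}_v}{\av{e^{i\alpha_j(\xi_j-1)}}_v}.
\]
By Eq.~(\ref{one}), the ratio equals
$3ic\mu_j\alpha_j-6c(1+\mu_j)\alpha_j^2+O(|\alpha_j|^3)$. The $\mu_j$ alternate in sign. Pairing
neighbors, we get $|\sum_j\mu_jh(x_j/\ell)|\le\int|h'|$ for every Schwartz function $h$. The
terms of $W$ that contain $\mu_j$ thus add up to $O(\ell^{-1/2})$. The remainder terms add up to
$O(\ell^{-1/2})$ in $L^1$. The law of large numbers then gives $W\to-c\int g'f^2$ in $L^1$.

Similarly,
\[
\ln\Phi=i\Big(\sum_j\alpha_j-\Big\langle\sum_j\alpha_j\Big\rangle\Big)
-\frac12\sum_j(5-3\mu_j)\alpha_j^2+O\Big(\sum_j|\alpha_j|^3\Big).
\]
The centered Poisson sum tends in law to a Gaussian of variance $|f|_2^2/6$. The other terms
tend in probability to $-5|f|_2^2/12$. As $|\Phi|\le1$, we have $\av{\Phi}\to e^{-|f|_2^2/2}$,
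and $\av{\Phi W}$ tends to the product of the two limits. Taking real parts, and using
$c/\sqrt6=1/\sqrt2$ in Eq.~(\ref{key2}), we find
\[
\liminf_{K\to0}K^{-3/2}\,\bar\Gamma(K)\ge\frac1{\sqrt2}\,e^{-|f|_2^2/2}\,\Big|\int g'f^2\Big| .
\]
Finally, take $\hat f$ even and zero near the origin, and $\hat g(k)=-i\,\mathrm{sgn}(k)\hat
f(k)$. Let $\hat f$ tend to $\sqrt\pi$ almost everywhere on $[-1,1]$. Then $|f|_2\to1$, the
transform of $f^2$ tends to $1-|k|/2$ on that interval, and
\[
\int g'f^2\to\frac1{2\pi}\int_{-1}^1\sqrt\pi\,|k|\Big(1-\frac{|k|}2\Big)dk=\frac1{3\sqrt\pi}.
\]
This proves Eq.~(\ref{main2}). \eop
\medskip

Theorem 2 gives the full exponent $1/3$ once the wave number is left free. Let
$\kappa_k(t)=N_t(k)^2/8t$ be the conductivity at wave number $k$ in the frame of the sound. At
$k=0$ it is the truncated Green-Kubo integral $\int_0^t(1-s/t)C(s)\,ds$.

\medskip
\noindent{\bf Corollary.} {\it For any two masses,
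$\limsup_{t\to\infty}t^{-1/3}\sup_k\kappa_k(t)>0$.}

\smallskip
{\it Proof.} Equation (\ref{cons}) says that $u(x,s)-u(x,0)=-\partial_xY_s(x)$. Comparing
spectral densities in $x$ gives, for almost every $k$,
\[
k^2N_s(k)^2=12\,|\hat w(k)|^2\int\big[1-\cos((\omega-ck)s)\big]\,S_k(d\omega)\le24 .
\]
We divide by $s^2$ and integrate. With $s=k^{-3/2}\sigma$ and $k>0$, this yields
\[
6\pi|\hat w(k)|^2\,k^{-3/2}\,\Gamma(k)=\int_0^\infty k^2N_s(k)^2\,\frac{d\sigma}{\sigma^2}.
\]
Suppose that $\sup_kN_s(k)^2=o(s^{4/3})$ as $s\to\infty$. Since also $N_s\le As$, the factor
$k^2N_s(k)^2$ is at most $\min(24,A\sigma^{4/3})$, and it tends to zero as $k\to0$ at fixed
$\sigma$. Dominated convergence and $\hat w(0)=1$ give $\Gamma(k)=o(k^{3/2})$, which contradicts
Theorem 2. \eop
\medskip

In conclusion, the hard point gas with alternating masses has no finite Green-Kubo conductivity,
either at the golden mass ratio of \cite{GHN} or at any other. A tail $t^{-1.3}$ of the total
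current correlation can only be a transient or a finite size effect. If
$C(t)\sim t^{-1+\delta}$, then $\delta\ge2-\sqrt3$. This excludes $0.17$ and $0.255$ as
asymptotic values of $\delta$. It also shows that the exponents of \cite{HG} cannot equal
$\delta$ at those mass ratios where they lie below $0.267$. The mean width of the sound line is
at least of the order that KPZ scaling predicts.

Three questions remain open. First, we have not reached $\delta=1/3$ for the total current. By
the Corollary, it would be enough to show that $\sup_k\kappa_k(t)\le A\kappa_0(t)$. Second, all
our bounds are lower bounds. They hold also for equal masses, where transport is ballistic, so a
matching upper bound has to use the inequality of the masses. Third, our theorems concern the
equilibrium dynamics of the infinite gas. They do not determine the stationary flux between two
reservoirs, whose relation to Eq.~(\ref{GK}) is not proved for this model.

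\end{document}
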